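\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}
\def\m{{\mathfrak m}}
\def\ep{\varepsilon}
\def\tr{{\rm tr}}

\title{Large order behavior of the $\phi^4$ beta function in minimal subtraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the beta function of the $O(N)$ symmetric $\phi^4$ theory in minimal subtraction, summed over all Feynman graphs. We prove that its Borel transform is holomorphic in the disc whose radius is the action of the Lipatov instanton, and that it is singular where the boundary of this disc meets the negative axis. Thus the series diverges at exactly the predicted factorial rate, and the leading renormalon singularity is absent. The same holds for the Wilson--Fisher $\ep$-expansion of the critical exponent $\omega$, and the upper bound holds for the exponent $\eta$. The proof starts from closed equations at the fixed point, in which the counterterms that produce renormalons do not occur. We show that these equations are governed at large order by graphs with one large primitive piece. We estimate such pieces in configuration space by the sharp Sobolev inequality, and we show that the remaining subdivergences exponentiate, so that they cannot cancel the singularity.
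\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{CM} Ceyhan and Marcolli treat Feynman amplitudes as integrals over configuration spaces, renormalize them by Birkhoff factorization, and read off a beta function from the counterterms. The prototype of their construction is minimal subtraction in dimensional regularization \cite{CK}, which gives the beta function used to compute the $\ep$-expansion of critical exponents \cite{WF}. Both constructions proceed one graph at a time, and say nothing about the sum over all graphs of high order. We determine here the growth of this sum, for minimal subtraction in the $O(N)$ symmetric $\phi^4$ theory.

There are two classical predictions. With the normalization $\beta(g)=\frac{N+8}{3}g^2+\cdots$, the instanton calculus \cite{Lip}, \cite{BLZ}, \cite{MWB} places a singularity of the Borel transform at $t=-1$. The first ultraviolet renormalon \cite{tH2}, \cite{Par} lies closer to the origin, at $t=6/(N+8)$. It has long been expected that renormalons drop out of the minimally subtracted beta function, and resummations of the $\ep$-expansion rely on this, see \cite{KP}. The question has been examined with the seven known orders \cite{DM}, \cite{Sha}, by numerical integration of primitive graphs \cite{Bal}, \cite{BF}, and in a tropical model \cite{BP}. The classical rigorous results concern massive Green functions in exactly four dimensions. They give a factorial upper bound \cite{dCR}, the Lipatov upper bound when renormalon effects are left out \cite{MNRS}, and an upper bound at the renormalon rate \cite{DFR}. We know of no earlier proof that the minimally subtracted beta function diverges, or that its Borel transform converges anywhere.

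In \S \ref{MSSec} we state our result, Theorem \ref{main}: the Borel transform of $\beta$ is holomorphic for $|t|<1$ and singular at $t=-1$. We reduce it to the corresponding statement for the $\ep$-expansion.

In \S \ref{FixSec} we derive closed equations for the critical exponents. We use the expansion in effective couplings of \cite{GN}, \cite{Riv}, together with full propagators. At the fixed point both are pure powers of the scale, so the logarithms that build up renormalons never appear.

In \S \ref{BoundSec} we bound the integrals in these equations, uniformly for complex dimensions near four. The multiscale method is that of \cite{dCR}, \cite{FMRS}.

In \S \ref{PrimSec} we pass to configuration space and find the exponential growth rate of the sum over primitive graphs. The use of the Sobolev inequality goes back to \cite{Lip}, \cite{MNRS}. Conformal invariance allows large sets of points to concentrate, and we exclude this by an argument modeled on \cite{Lions}.

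In \S \ref{SubSec} we treat graphs with subdivergences. We show that the only ones that matter are primitive graphs with one-loop insertions, and that these insertions exponentiate. In \S \ref{BorelSec} we deduce the theorem.

\section{Minimal subtraction and the Borel plane}\label{MSSec}

\subsection{The renormalization group functions}

Fix a real number $N\geq1$ and set $b=(N+8)/3$. Consider the massless Euclidean theory in dimension $D=4-\ep$ with interaction $(4\pi)^{D/2}g_0(\phi^2)^2/4!$, and let $\cG(p)$ be its bare full propagator. We use the following standard facts \cite{tH1}, \cite{BM}, with the renormalization scale set to one. Minimal subtraction gives series $g_0/g=1+O(g)$ and $Z=1+O(g^2)$, whose higher coefficients are polynomials in $1/\ep$ without constant term. The coefficients of $Z^{-1}\cG(p)$, as a series in $g$, are holomorphic at $\ep=0$. Moreover,
\begin{equation}\label{RG}
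\partial_g\log g_0=\frac{\ep}{\ep g-\beta(g)},\qquad \partial_g\log Z=\frac{-2\gamma(g)}{\ep g-\beta(g)},
\end{equation}
where $\beta(g)=bg^2+\cdots$ and $\gamma(g)=O(g^2)$ do not depend on $\ep$. The Wilson--Fisher fixed point is the formal solution $g_*=\ep/b+\cdots$ of $\beta(g)=\ep g$. Its exponents are the formal series
$$ \omega(\ep)=\beta'(g_*)-\ep=\ep+O(\ep^2),\qquad \eta(\ep)=2\gamma(g_*). $$
For $f=\sum f_kx^k$ we write $\cB f(t)=\sum f_kt^k/k!$.

\begin{thm}\label{main}
Let $N\geq 1$.
\begin{enumerate}
\item The series $\cB\beta$ and $\cB\gamma$ converge for $|t|<1$, and $\cB\beta$ is singular at $t=-1$.
\item The series $\cB\omega$ and $\cB\eta$ converge for $|t|<b$, and $\cB\omega$ is singular at $t=-b$.
\end{enumerate}
In particular $\beta(g)$ and $\omega(\ep)$ diverge, and their coefficients satisfy
$$ \limsup_{k\to\infty}\Big|\frac{\beta_k}{k!}\Big|^{1/k}=1,\qquad \limsup_{k\to\infty}\Big|\frac{\omega_k}{k!}\Big|^{1/k}=\frac{3}{N+8}. $$
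\end{thm}

\subsection{Changes of variable}

We recall a standard fact, see \cite{MS}.

\begin{lem}\label{star}
Let $\Omega$ be open and star-shaped about $0$. The series $f$ for which $\cB f$ converges near $0$ and extends holomorphically to $\Omega$ form an algebra. It is stable under derivatives, primitives, division by $x$, substitution into convergent series, and composition with and inversion of its elements $x+O(x^2)$.
\end{lem}

\proof Use $\hat f=(\cB f)'$. The linear operations act by differentiation and radial integration. Products become convolutions, and $|\hat f^{*k}(t)|\leq M^k|t|^{k-1}/(k-1)!$ on a star-shaped compact set where $|\hat f|\leq M$. In the variable $w=1/x$, the derivative $\partial_w$ multiplies $\hat f$ by $-t$, and a translation multiplies it by an exponential. For $\chi=O(1/w)$, the series $\sum\chi^k\partial_w^kf/k!$ for $f(w+\chi)$ and $w+\sum(-1)^k\partial_w^{k-1}(\chi^k)/k!$ for the inverse of $w+\chi$ therefore converge after Borel transformation.
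\endproof

\begin{cor}\label{reduce}
Part (2) of Theorem \ref{main} implies part (1).
\end{cor}

\proof Differentiating $\beta(g_*)=\ep g_*$ gives $d\log g_*/d\ep=1/\omega$, so that
$$ g_*=\frac{\ep}{b}\exp\int_0^\ep\Big(\frac1{\omega(u)}-\frac1u\Big)du. $$
The inverse of this series is $\ep=\beta(g)/g$. Hence $\beta$ belongs to one of the algebras of Lemma \ref{star} if and only if $\omega$ does, as a series in $\ep/b$. Apply this to the unit disc, and to its union with a thin sector extending slightly beyond $-1$. Finally, $2\gamma(g)=\eta(\beta(g)/g)$.
\endproof

In the following, $C$ denotes constants that depend only on $N$, unless a subscript indicates otherwise. We write $o_\delta(1)$ for a quantity that tends to zero with $\delta$.

\section{Effective couplings and the fixed point}\label{FixSec}

\subsection{Feynman graphs}

All vertices are four-valent, counting the legs, which are labelled. For a set $S$ of vertices, let $e(S)$ be the number of edges inside $S$ and set $\partial S=4|S|-2e(S)$. A {\em skeleton} is a connected graph with at least two vertices and with two or four legs, such that $\partial S\geq4$ for every nonempty proper $S$. These are the 1PI graphs without self-energy insertions or tadpoles. A skeleton with $L$ loops has $L+1$ vertices and $2L$ edges if it has four legs, and $L$ vertices and $2L-1$ edges if it has two.

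A set with $|S|\geq2$ and $\partial S=4$ is {\em divergent}. It spans a four-leg skeleton. Skeletons are preserved by contraction of proper divergent sets and by insertion of four-leg skeletons at vertices. A four-leg skeleton is {\em primitive} if it has no proper divergent set. The weight of a graph with $V$ vertices is
$$ w(G)=\frac{3^{-V}}{|{\rm Aut}\,G|}\sum_\pi N^{|\pi|}, $$
where $\pi$ pairs the half-edges at each vertex and $|\pi|$ counts the resulting closed strands. The three one-loop skeletons have total weight $b/2$.

Let $U_G=\sum_T\prod_{e\notin T}\alpha_e$ be the graph polynomial, a sum over spanning trees. If $G$ has two legs, let $\rho=U^*_G/U_G$ be the effective resistance between the vertices that carry them. Here $U_G^*$ is the polynomial of the graph with these two vertices identified. We set $\alpha_v=\min_{e\ni v}\alpha_e$. We write $\int'$ for the integral over $\max_e\alpha_e=1$, which is the projective integral when the integrand is scale invariant.

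\subsection{Subtractions}

For a proper divergent set $S$, put
$$ \lambda_S=\frac{\max\{\alpha_e : e \text{ inside } S\}}{\min\{\alpha_e : e \text{ an edge leaving } S\}},\qquad \cD=\cD(\alpha)=\{S:\lambda_S<1\}. $$
The members of $\cD$ are components of subgraphs $\{e:\alpha_e\leq\tau\}$, so they are nested or disjoint. Multiply the parameters inside each $S\in\cD$ by a variable $t_S$, and divide $U$ and $U^*$ by $\prod t_S^{L(S)}$, where $L(S)$ is the loop number of $S$. This gives polynomials $U(t)$ and $U^*(t)$ with nonnegative coefficients. Let $\tau_S$ denote evaluation at $t_S=0$ in place of $t_S=1$, so that $\tau_SU_G=U_SU_{G/S}$. We set
$$ R=\prod_{S\in\cD(\alpha)}(1-\tau_S),\qquad U_\cD=U(0), $$
\begin{equation}\label{kernel}
\Pi_G=\int' \prod_e\alpha_e^{b_e}\prod_v\alpha_v^{c_v}\; R\big[U^{-D/2}\rho^{a}\big].
\end{equation}
For four legs the factor $\rho^a$ is omitted. For two legs $a=1-L\ep/2-\sum b_e-\sum c_v$, which makes the integrand scale invariant. By Corollary \ref{major} below, $\Pi_G$ is holomorphic in $(\ep,b_e,c_v)$ near the origin. If $z$ and $h$ are sums of powers, we write $\Pi_G[z,h]$ for the multilinear expression obtained by putting $z(\alpha_e)$ in place of $\alpha_e^{b_e}$ and $h(\alpha_v)$ in place of $\alpha_v^{c_v}$.

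\subsection{The effective expansion}

Since $p^2\cG(p)$ is a series in $g_0|p|^{-\ep}$, we can write $\cG(p)=\int_0^\infty z(t)e^{-tp^2}dt$, where $z(t)$ is a series in $g_0t^{\ep/2}$. Define the effective coupling
$$ h(t)=-g_0+\sum_{G \text{ four legs}}w(G)(-g_0)^{V}\int_{\alpha_e\leq t}U^{-D/2}\prod_ez(\alpha_e)\,d\alpha_e . $$
Here and below all sums run over skeletons. The Dyson equation reads
\begin{equation}\label{Dyson}
\cG(p)^{-1}=p^2-\sum_{G\text{ two legs}}w(G)(-g_0)^V\int U^{-D/2}(e^{-p^2\rho}-1)\prod_ez(\alpha_e)\,d\alpha_e .
\end{equation}
At any fixed order in $g_0$ these integrals converge absolutely for small $\ep>0$, because every proper subgraph has at least twice as many edges as loops.

\begin{lem}\label{effective}
The following identities hold:
\begin{equation}\label{flow}
h'(1)=\sum_{G\text{ four legs}}w(G)\,\Pi_G[z,h],
\end{equation}
\begin{equation}\label{Dyson2}
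(1-\partial_{p^2})\,\cG^{-1}\big|_{p^2=1}=\sum_{G\text{ two legs}}w(G)\Big(\frac{\Gamma(2-a)}{a}\,\Pi_G\Big)[z,h].
\end{equation}
\end{lem}

\proof In each bare integrand insert $1=\prod_{S\in\cD}((1-\tau_S)+\tau_S)$, and group the terms according to the maximal sets that carry $\tau_S$. Inside these sets the factors add up to $1$ again. Contract the sets, obtaining a skeleton $G'$. The remaining factors form the operator $R$ of $G'$. The only condition on the graph contracted to a vertex $v$ is that its parameters are less than $\alpha_v$. The sum over these graphs and their leg labellings, including the bare vertex, is $h(\alpha_v)$ times the $O(N)$ vertex. This proves \eqref{flow}. In \eqref{Dyson} the integral over the overall scale then gives $\Gamma(-a)(p^2\rho)^a$ in each term, and \eqref{Dyson2} follows.
\endproof

Both identities are unchanged if we replace $(\cG,z,h)$ by $(\cG/Z,\,z_R=z/Z,\,h_R=Z^2h)$. Call a series in $g$ {\em regular} if its coefficients are holomorphic at $\ep=0$.

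\begin{lem}\label{regular}
The series $z_R(t)$ and $h_R(t)$ are regular.
\end{lem}

\proof At each order, $z_R$ and $h_R$ are finite sums of powers $t^{j\ep/2}$. A holomorphic function of the exponents, applied to regular series, gives a regular series. Indeed, its Taylor monomials act as derivatives in $\log t$, and a remainder of high degree cancels all poles in $\ep$. Applying $1/\Gamma(1+b_e)$ to $\cG/Z$ shows that $z_R$ is regular.

Write $h_R=\sum h_k(t)g^k$, with $h_1=-1$, and suppose that $h_j$ is regular for $j<k$. By \eqref{flow} and scaling, $th_k'(t)$ is regular. So $h_k(1)$ is meromorphic and $h_k(t)-h_k(1)$ is regular. At order $g^{k+1}$ in \eqref{Dyson2}, the function $h_k$ occurs only in the two-loop graph, whose kernel is positive at the origin. All other terms are regular, hence so is $h_k(1)$.
\endproof

\subsection{Equations for the exponents}

Put $y=(\ep,\eta,\omega)$, considered for the moment as independent variables. Let $B(x,y)=\sum w(G)x^{L}\Pi_G$ be the sum over four-leg skeletons, with
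$$ b_e=-\eta/2,\qquad c_v=\eta-\ep/2 . $$
Define $B_1$ and $B_2$ in the same way, with an extra factor $\sum_v\alpha_v^{-\omega/2}$, respectively $\sum_e\alpha_e^{-\omega/2}$, in the integrand. Let $A,A_1,A_2$ be the same sums over two-leg skeletons. Then $a=1-\eta/2$ in $A$, and $a=1-\eta/2+\omega/2$ in $A_1,A_2$. At $y=0$ the linear terms of $B,B_1,B_2$ are $bx/2,\,bx,\,bx$. The series $A,A_1,A_2$ are divisible by $x^2$.

\begin{prop}\label{system}
There are series $x=-\ep/b+O(\ep^2)$ and $r=O(\ep)$ that satisfy, together with the exponents $\eta(\ep)$ and $\omega(\ep)$, the equations
\begin{equation}\label{sys}
\eta-\frac\ep2=B,\qquad \eta=\Phi_1A,\qquad -\frac\omega2=B_1-B+rB_2,\qquad (\omega-\eta)\,r=\Phi_2\,(A_1+rA_2).
\end{equation}
Here $\Phi_1(y)$ and $\Phi_2(y)$ are holomorphic near $0$, with value $2$ at $0$.
\end{prop}

\proof Both $z(t)$ and $x(t)=t^{\ep/2}z(t)^2h(t)$ depend only on $g_0t^{\ep/2}$. Let $\bar g(t)$ solve $2t\,\bar g'=\ep\bar g-\beta(\bar g)$ with $\bar g(1)=g$. Then \eqref{RG} gives
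$$ x(t;g)=x(1;\bar g(t)),\qquad z_R(t;g)=z_R(1;\bar g(t))\exp\Big(-\int_1^t\gamma(\bar g(u))\frac{du}u\Big). $$
By Lemma \ref{regular} these are identities in $\R[\log t][[g,\ep]]$. The kernels act on such series through their Taylor expansions, so we may differentiate in $g$ and substitute $g=g_*$. There $\bar g=g_*$ and $\partial_g\bar g=t^{-\omega/2}$, whence
$$ z_R=z_*t^{-\eta/2},\quad h_R=h_*t^{\eta-\ep/2},\quad \partial_g\log z_R=u_0+u_2t^{-\omega/2},\quad \partial_g\log h_R=-2u_0+u_1t^{-\omega/2}. $$
The $u_i$ are Laurent series in $\ep$, and $u_1+2u_2=\partial_g\log x(1)\neq0$.

Set $x=z_*^2h_*$ and $a=1-\eta/2$. Since $Z/\cG=(p^2)^a/(z_*\Gamma(a))$, Lemma \ref{effective} gives the first two equations, with $\Phi_1=2\Gamma(a)\Gamma(2-a)/a$. In the derivatives of \eqref{flow} and \eqref{Dyson2} the terms with $u_0$ cancel, because they describe a change of $Z$. With $a'=a+\omega/2$, what remains is
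$$ \Big(\eta-\frac\ep2-\frac\omega2\Big)u_1=u_1B_1+u_2B_2,\qquad \frac{(\omega-\eta)\,\Gamma(a-\omega/2)}{2\,\Gamma(a)^2}\,u_2=\frac{\Gamma(2-a')}{a'}(u_1A_1+u_2A_2). $$
The last equation gives $u_2=O(\ep)u_1$. So $u_1\neq0$, and we take $r=u_2/u_1$.
\endproof

\begin{rem}{\rm
For $N=1$ one computes $B(x,0)=\frac32x+(3+9\log2)x^2+\cdots$. The logarithm cancels in \eqref{sys}, which gives the known values $\eta=\ep^2/54+\cdots$ and $\omega=\ep-17\ep^2/27+\cdots$.}
\end{rem}

\section{Parametric space: uniform bounds}\label{BoundSec}

\subsection{The effect of subtractions}

\begin{lem}\label{subtract}
Let $d=|\cD|$ and $|\ep|\leq1$. Then
$$ \big|R[U^{-D/2}]\big|\leq \big|U_\cD^{-D/2}\big|\prod_{S\in\cD}C\min(1,d|S|\lambda_S). $$
For two legs and $|a-1|\leq1/2$, the same bound, multiplied by $\rho^{{\rm Re}\,a}$, holds for $R[U^{-D/2}\rho^a]$.
\end{lem}

\proof We claim that, for $\cD'\subset\cD$ and $t\in[0,1]^\cD$,
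\begin{equation}\label{deriv}
\Big(\prod_{S\in\cD'}\partial_{t_S}\Big)U(t)\leq U(t)\prod_{S\in\cD'}27|S|\lambda_S .
\end{equation}
The monomial of a tree $T$ has degree $d_S=|S|-1-|T\cap S|\leq3$ in $t_S$, where $T\cap S$ is the set of edges of $T$ inside $S$. If $d_S>0$, add an edge $f$ of $S$ joining two components of $T\cap S$, and remove from the resulting cycle an edge $e$ that leaves $S$. This raises no degree. It lowers by one the degrees of the members of $\cD$ that contain $f$ but not $e$. These members form a chain, so $\alpha_f/\alpha_e$ is at most the product of their $\lambda$'s.

Start from a tree with $d_S>0$ for all $S\in\cD'$. Go through $\cD'$ in a fixed order, and make one exchange for each $S$ whose degree has not yet been lowered. A given tree is reached from at most $\prod(8|S|+1)$ trees, and \eqref{deriv} follows. The argument also applies to $U^*$: a divergent set contains at most one of the two identified vertices, so the cycle still has an edge leaving $S$.

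Now take $\cD'=\{S:d|S|\lambda_S<1\}$. Write $1-\tau_S=\int_0^1dt_S\,\partial_{t_S}$ for $S\in\cD'$, and expand the other factors of $R$. The coefficients in the chain rule add up to at most $(Cd)^{|\cD'|}$. We conclude by \eqref{deriv}, by $U(t)\geq U_\cD$, and by the monotonicity $\rho(t)\leq\rho$ of effective resistance.
\endproof

For a four-leg skeleton with $L$ loops we define the scale invariant majorants
$$ \m_G=U_\cD^{-2}\prod_{S\in\cD}C\min(1,d|S|\lambda_S)\ \leq\ \tilde\m_G=(CL^{1/2})^d\,U_\cD^{-2}\prod_{S\in\cD}\lambda_S^{1/4}. $$

\subsection{Clusters}

Let $G$ be a four-leg skeleton and normalize $\max\alpha_e=1$. Let $E_\tau$ be the subgraph formed by the edges with $\alpha_e\leq\tau$. Its components are the {\em clusters}. A cluster with $k$ vertices and $e$ edges has $c=4k-2e$ {\em free} half-edges. For $\tau<1$ we have $c\geq6$, unless the cluster belongs to $\cD$. Each $S\in\cD$ is a cluster on an interval of logarithmic length $-\log\lambda_S$. Let $c(\tau)$ be the total number of free half-edges, and set
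$$ \Delta=\int_0^1c(\tau)\frac{d\tau}\tau=\sum_v\ \sum_{e\ni v}\log\frac{\alpha_e}{\alpha_v}. $$
The last sum includes the legs, with parameter $1$. Let $U^\tr$ be the largest monomial of $U$. Its tree spans every cluster, so $U^\tr\leq U_\cD\leq4^LU^\tr$.

\begin{lem}\label{trop}
There is $k(\tau)\geq c(\tau)/16$, depending only on $E_\tau$, such that
$$ (U^\tr)^{-2}\prod_e\alpha_e\prod_{S\in\cD}\lambda_S^{1/4}=\exp\Big(-\int_0^1k(\tau)\frac{d\tau}{\tau}\Big)\leq e^{-\Delta/16}. $$
For primitive graphs $16$ can be replaced by $6$. The quantities $\log U^\tr-\sum_v\log\alpha_v$, $\sum_e\log\alpha_e-2\sum_v\log\alpha_v$ and $-\log\alpha_e$ lie between $0$ and $\Delta$. For $\kappa>0$ we have $\int'e^{-\kappa\Delta}\prod\alpha_e^{-1}\leq C_\kappa^L$.
\end{lem}

\proof The numbers $-\log U^\tr$, $-\sum\log\alpha_e$ and $-\sum\log\alpha_v$ are the integrals, against $d\tau/\tau$, of the numbers of loops, edges and vertices of $E_\tau$. A cluster therefore contributes $(c-4)/2$ to $k(\tau)$ if $c\geq6$, and $1/4$ if $c=4$. It contributes $c/2-1$ and $c/2$ to the next two quantities, and $c(\tau)\geq1$ for $\tau\geq\alpha_e$.

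For the integral, order the edges, starting from the largest, so that each meets an earlier one. The logarithms of the ratios of their parameters are coordinates. Their absolute values add up to at most $3\Delta$.
\endproof

\begin{cor}\label{major}
The kernels \eqref{kernel} are holomorphic near the origin. For $y$ in a neighborhood of $0$ independent of the graph, the integrand of $G$ in $B$ is bounded by $e^{C|y|(L+\Delta)}\m_G$. The coefficient of $x^{L+1}$ in $A$ is bounded by
$$ C\sum_{G\text{ four legs},\ L\text{ loops}}w(G)\,({\rm diam}\,G)^{1+|y|}\int'e^{C|y|(L+\Delta)}\m_G . $$
For $B_1,B_2,A_1,A_2$ these bounds hold with an extra factor $3L$.
\end{cor}

\proof For four legs, combine Lemmas \ref{subtract} and \ref{trop}. For two legs, cut the edge with $\alpha_e=1$. This leaves a four-leg skeleton $G$ with the same $\cD$, $\lambda_S$ and $\alpha_v$. The polynomial $U_\cD$ does not increase, and at most one closed strand is opened. If $\sigma\leq1$ is the largest parameter of $G$, then $\rho\leq\sigma\,{\rm diam}\,G$. The integral over $\sigma$ is thus of the form $\int_0^1\sigma^{1+O(|y|)}d\sigma/\sigma$. For a fixed graph the same estimates allow arbitrary small exponents.
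\endproof

In particular, the period $P(G)=\int'U^{-2}$ of a primitive graph satisfies
\begin{equation}\label{crude}
16^{-L}\leq P(G)\leq C^L .
\end{equation}

\subsection{Graphs with many cycles}

\begin{lem}\label{rare}
Fix $\delta>0$. Pair the half-edges at $n$ four-valent vertices uniformly at random, leaving at most four unpaired. The probability of obtaining $\delta n$ edge-disjoint cycles is $O(e^{-Mn})$ for every $M$.
\end{lem}

\proof Half of the cycles have length at most $4/\delta$. Since degrees are bounded, $q=\lfloor\delta'n\rfloor$ of these are vertex-disjoint, with $\delta'>0$ depending on $\delta$. There are at most $C_\delta^nn^e/q!$ possible families of $q$ such cycles with $e$ edges in all. Each occurs with probability at most $C^nn^{-e}$.
\endproof

We call a family of graphs {\em rare} if it satisfies this bound. It can be ignored in any sum in which each graph has weight at most $C^n/|{\rm Aut}\,G|$.

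\section{Configuration space: primitive graphs and the Sobolev inequality}\label{PrimSec}

Let $P_L=\sum w(G)P(G)$, summed over primitive graphs with $L$ loops. This section proves the following.

\begin{prop}\label{prim}
$\limsup_{L\to\infty}(P_L/L!)^{1/L}=1$.
\end{prop}

Outside a rare family we have $1\leq N^{|\pi|}\leq N^{\delta L}$. By \eqref{crude} we may therefore assume $N=1$. In this section vertices are labelled and legs are not.

\subsection{Configurations of points on the sphere}

Join the legs of a primitive graph with $L\geq3$ loops to a new vertex. This gives a simple four-regular graph $\Gamma$ on $n=L+2$ vertices, with $\partial S\geq6$ for $2\leq|S|\leq n-2$. Let $\cP_n$ be the set of such graphs. The period depends only on $\Gamma$. It equals the integral of $\prod_e|x_e|^{-2}\prod_vd^4x_v/\pi^2$, with three vertices fixed at $0$, a unit vector and $\infty$, see \cite{Sch}. Here $x_e$ is the difference of the endpoints of $e$.

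Let $\mu$ be the uniform probability measure on the unit sphere $S^4\subset\R^5$. Stereographic projection turns the integrand into the M\"obius invariant measure
\begin{equation}\label{measure}
(3/2)^n\prod_{e}K_e\;d\mu^n,\qquad K(x,x')=\frac{4}{3|x-x'|^2}\geq\frac13,
\end{equation}
where $K_e$ is $K$ evaluated at the endpoints of $e$. The image of this measure under projection to three vertices is $P(\Gamma)$ times a fixed locally finite measure on triples of distinct points.

Every configuration of distinct points has a M\"obius image with $\sum x_v=0$, see \cite{Spr}. So it is moved into $\Omega_n=\{|\sum x_v|\leq n/100\}$ by a set of transformations of Haar measure at least $1/C$. This gives
\begin{equation}\label{gauge}
(2/3)^nP(\Gamma)\leq C\int_{\Omega_n}\prod_eK_e\,d\mu^n .
\end{equation}
Set
$$ Z_n=\sum_{\Gamma\in\cP_n}(2/3)^nP(\Gamma),\qquad \nu_n=\frac{(4n-1)!!}{24^n}=e^{o(n)}(2/3)^nn!^2, $$
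and $\Theta=\max(\frac12,\limsup(Z_n/\nu_n)^{1/n})$, which is finite by \eqref{crude}. Since $P_L=24n(3/2)^nZ_n/n!$, we have to show that $\Theta=1$.

\subsection{Smooth kernels}

We have $K=\frac13\sum_{i\geq0}(\frac{1+x\cdot x'}2)^i$. Let $K^{(m)}$ be the sum of the first $m$ terms. Then $1/3\leq K^{(m)}\leq m$, and $K^{(m)}\to K$ uniformly away from the diagonal.

\begin{lem}\label{Sobolev}
For fixed $m$, the mean of $\int\prod_eK^{(m)}_ed\mu^n$ over all pairings of the $4n$ half-edges lies between $(\iint K^{(m)}d\mu\,d\mu)^{2n}$ and $e^{o(n)}$.
\end{lem}

\proof As operators, $0\leq K^{(m)}\leq K$, and $K^{(m)}$ has finite rank. Let $\varphi$ be the Gaussian field with this covariance. By Wick's theorem the mean is $\E(\int\varphi^4d\mu)^n/(4n-1)!!$. The lower bound follows from $\int\varphi^4\geq(\int\varphi)^4$. The kernel $K$ is the Green function of $1-\frac12\nabla^2$, so the sharp Sobolev inequality on $S^4$, see \cite{Be}, reads
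$$ \|\varphi\|_4^2\leq\int\big(\tfrac12|\nabla\varphi|^2+\varphi^2\big)d\mu=\langle\varphi,K^{-1}\varphi\rangle . $$
The right side is at most $\langle\varphi,(K^{(m)})^{-1}\varphi\rangle$, which is a $\chi^2$ variable with a fixed number of degrees of freedom. Its $2n$-th moment is $n^{O(1)}(4n-1)!!$.
\endproof

\subsection{Completion of convergent graphs}

Call a graph $H$ {\em convergent} if it has no looping edge and $\partial S\geq6$ whenever $|S|\geq2$. It need not be connected. Let $I(H)=\int\prod K_e\,d\mu^k$, and let $I_{k,c}$ be the sum of $I(H)$ over convergent graphs with $k$ vertices and $c$ legs.

\begin{lem}\label{complete}
We have $I(H)\leq C^k$. For $\delta n\leq k\leq n$, $c\leq2\theta n$ and $n$ large,
$$ c^{c/2}I_{k,c}\leq e^{o_\theta(1)n}\,\Theta^k\nu_k . $$
\end{lem}

\proof A random cubic graph on $c$ vertices has girth at least $6$ with probability bounded below. With probability tending to one, it is an expander and has no subgraph of bounded size with more edges than vertices \cite{Bo}, \cite{Wor}. So for large even $c$ there are at least $C^{-c}c^{3c/2}$ cubic graphs $Q$ in which every set of $i$ vertices, $1\leq i\leq c/2$, has at least $\min(i+2,6)$ outgoing edges.

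After adding a bounded number of isolated vertices to $H$, we may assume that $c$ is large. Attach the legs of $H$ to distinct vertices of such a $Q$. We claim that the result $\Gamma$ lies in $\cP_{k+c}$. Let $S$ and its complement have at least two vertices each. We may assume that $S$ has $i\leq c/2$ vertices in $Q$. The cases $i=0$ and $i\geq4$ are clear. For $1\leq i\leq3$, we have $\partial S\geq(i+2)+(4-i)$ if $S$ meets $H$, and $\partial S\geq2i+2\geq6$ otherwise.

Now restrict three vertices of $Q$ to fixed disjoint closed caps, and use $K\geq1/3$ on the new edges. This gives $I(H)\leq C^c(2/3)^{k+c}P(\Gamma)$, and the first claim follows from \eqref{crude}. Each $H$ has at least $C^{-c}c^{5c/2}$ distinct completions, and $\Gamma$ determines $H$. Hence $I_{k,c}\leq C^cc^{-5c/2}Z_{k+c}$. Finally, $Z_{k+c}\leq e^{o(n)}\Theta^k\nu_k(Cn)^{2c}$ and $(Cn/c)^{2c}=e^{o_\theta(1)n}$.
\endproof

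\subsection{The growth rate}

\begin{proof}[Proof of Proposition \ref{prim}]
{\em Lower bound.} To make a four-valent graph convergent, first cut the looping edges. Then repeatedly choose a minimal set with $|S|\geq2$ and $\partial S\leq4$, and cut its outgoing edges and at most three edges inside it. The chosen sets are disjoint and contain cycles. By Lemma \ref{rare}, at most $\theta n$ edges are cut, outside a rare family. Lemmas \ref{Sobolev} and \ref{complete} give, for large $n$,
$$ \tfrac12\Big(\iint K^{(m)}\Big)^{2n}\nu_n\leq m^{\theta n}\sum_{c\leq2\theta n}c^{c/2}I_{n,c}\leq m^{\theta n}e^{o_\theta(1)n}\Theta^n\nu_n . $$
Letting $\theta\to0$ and then $m\to\infty$, we get $\Theta\geq1$.

\smallskip
{\em Choice of a scale.} For a configuration in $\Omega_n$, define $j_e\geq0$ by $2^{-j_e}<|x_e|\leq2^{1-j_e}$. Let $c_j$ be the number of free half-edges of the subgraph $\{e:j_e\geq j\}$. Integrate along a spanning tree that spans all components of these subgraphs. The configurations with given indices then contribute to \eqref{gauge} at most $C^n\prod2^{4-c}$. The product runs over $j\geq1$ and over the components, each with its number $c$ of free half-edges.

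We have $c\geq6$ unless the component has at least $n-1$ vertices. On $\Omega_n$ such a component has diameter at least $1/2$, which forces $j\leq\log_24n$. So the contribution is at most $C^n2^{-\sum c_j/3}$, and the least index is at most $\log_24n$. Summing over the indices as in Lemma \ref{trop}, we find $C_0$ such that the region $\sum c_j>C_0n$ contributes at most $e^{-n}$.

Fix $\delta\leq1/50$ and $\theta>0$. Choose $J_0$ large, and $J$ with $\sum_{j=J_0}^J1/j\geq C_0/\theta$. In the remaining region there is $j\in[J_0,J]$ with $jc_j\leq\theta n$. Let $W$ be the set of vertices that meet an edge of index at least $j$. Define the {\em cost} of a vertex set as $\sum(1+j_e)$, summed over its outgoing edges. The product of the $K_e$ over these edges is at most $4^{\rm cost}$. The cost of $W$ is at most $\theta n$.

\smallskip
{\em The case $|W|\leq\delta n$.} The integral over $W$ is at most $C^{\delta n}$, by Lemma \ref{complete}. On the edges disjoint from $W$ we have $K\leq(1+\delta)K^{(m)}$, for $m$ depending on $J$ and $\delta$. Restore the other edges by using $1\leq3K^{(m)}$, and sum over $W$ and $\Gamma$. By Lemma \ref{Sobolev}, the contribution to $Z_n$ is at most $e^{o_\delta(1)n}4^{\theta n}\nu_n$.

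\smallskip
{\em The case $|W|>\delta n$.} We claim that there is a set $S$ of cost at most $2\theta n$, with $\delta n\leq|S|\leq(1-\delta)n$. If $|W|\leq(1-\delta)n$, take $S=W$. Otherwise, choose a coordinate $\xi$ of $\R^5$ with $\sum\xi(x_v)^2\geq n/5$. On $\Omega_n$, each of the conditions $\xi\geq1/20$ and $\xi\leq-1/20$ holds for at least $n/25$ vertices. Take $S=W\cap\{\xi>u\}$, with $u$ uniform in $(-1/20,1/20)$. The hyperplane cuts an edge with probability at most $10|x_e|$. So the edges of index at least $j$ have mean cost at most $\theta n$, when $J_0$ is large. This proves the claim.

The graphs on $S$ and on its complement are convergent. By Lemma \ref{complete}, this case contributes at most
$$ 16^{\theta n}\sum_{k}\sum_{c\leq2\theta n}\binom nk\,c!\,I_{k,c}I_{n-k,c}\leq e^{o_\theta(1)n}\,\Theta^n\nu_n\sum_k\binom nk^{-1}, $$
where $\delta n\leq k\leq(1-\delta)n$. For $\theta$ small in terms of $\delta$, this is at most $(q\Theta)^n\nu_n$ with $q<1$. Altogether $\Theta\leq\max(e^{o_\delta(1)},q\Theta)$, and therefore $\Theta\leq1$.
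\end{proof}

\section{Graphs with subdivergences}\label{SubSec}

In this section $G$ is a four-leg skeleton with $L$ loops.

\subsection{Primitive pieces}

A {\em forest} $\cF$ is a maximal family of nested or disjoint divergent sets, including the whole vertex set. Every $\cD(\alpha)$ is contained in a forest. Each member of $\cF$, with its maximal proper submembers contracted, is a primitive graph, which we call a {\em piece}. The pieces $\gamma_1,\dots,\gamma_s$ partition the edges. If $\cD\subset\cF$, then $U_\cD\geq\prod U_{\gamma_i}$.

The measure $\prod U_{\gamma_i}^{-2}d\alpha$ is the product of the period measures of the pieces and of Lebesgue measure on their logarithmic scales. Link the pieces by $s-1$ pairs of adjacent edges. The logarithmic ratios of these pairs have total absolute value at most $3\Delta$, so
\begin{equation}\label{volume}
\int'_{\Delta\leq M}\ \prod_iU_{\gamma_i}^{-2}\leq\frac{(6M)^{s-1}}{(s-1)!}\prod_iP(\gamma_i).
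\end{equation}
The series $T=x+\sum_{(G,\cF)}w(G)x^{L+1}\prod P(\gamma_i)$ satisfies $T=x+\sum_LP_LT^{L+1}$. By Lagrange inversion, the pairs $(G,\cF)$ with $L$ loops and $s$ pieces satisfy
\begin{equation}\label{count}
\sum_{(G,\cF)}w(G)\prod_iP(\gamma_i)=\frac1{L+1}\binom{L+s}{s}\sum_{L_1+\cdots+L_s=L}P_{L_1}\cdots P_{L_s}.
\end{equation}
There are $\binom{L-1}{s-1}$ terms, and $\prod L_i!\leq(L-s+1)!$ in each. In particular, by \eqref{crude},
\begin{equation}\label{count2}
\sum_{(G,\cF)}w(G)\leq C^L(L-s)!\,.
\end{equation}

\subsection{Negligible contributions}

The {\em mass} of a set of pairs $(G,\alpha)$ is the sum of $w(G)\int'\m_G$ over it. A quantity, or a set with that mass, is {\em negligible} if it is $O(q^LL!)$ for some $q<1$.

\begin{prop}\label{upper}
We have $\sum_Gw(G)\int'\tilde\m_G\leq e^{o(L)}L!$. There is $C_1$ such that the region $\Delta>C_1L$ is negligible, even with an extra factor $e^{\Delta/64}$. For each small $\delta>0$, the following sets are negligible:
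\begin{enumerate}
\item $\cD$ lies in a forest that has more than $L/\log L$ pieces, or has no piece with more than $(1-\delta)L$ loops;
\item ${\rm diam}\,G>\delta L$;
\item $\min\alpha_e<e^{-\delta L}\max\alpha_e$.
\end{enumerate}
\end{prop}

\proof By Lemma \ref{trop} and \eqref{count2}, the region $\Delta>C_1L$ contributes at most $C^Le^{-C_1L/32}L!$ to the integral of $e^{\Delta/64}\tilde\m_G$. This fixes $C_1$, and from now on $\Delta\leq C_1L$.

Proposition \ref{prim} gives $P_L\leq C_\theta e^{\theta L}L!$ for each $\theta>0$. By \eqref{volume} and \eqref{count}, the forests with $s$ pieces contribute to the integral of $\tilde\m_G$ at most
$$ L\,e^{\theta L}L!\;(C_\theta L/s)^{3s}L^{-s/2}. $$
The last two factors have sum $e^{o(L)}$ over all $s$, and sum $O(e^{-L/3})$ over $s>L/\log L$. This proves the first claim and the first half of (1). For the second half use $\m_G\leq C^s\prod U_{\gamma_i}^{-2}$ with $s\leq L/\log L$. The pieces can be divided into two groups with at least $\delta L$ loops each, so $\prod L_i!$ is exponentially smaller than $L!$.

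Outside the set (1) we have $\int'\tilde\m_G\leq C^L$ for each graph, so rare families are negligible. Call $G$ {\em $(M,\theta)$-thin} if it has a strictly increasing chain of $\theta L$ vertex sets with $\partial S\leq M$. A difference of two such sets that has more than $M$ vertices contains a cycle. So thin graphs are rare, for fixed $M$ and $\theta$. In case (2), half of the balls around a suitable vertex have $\partial S\leq4/\delta+4$. Hence $G$ is thin.

For (3), put $M=2C_1/\delta$ and assume that $G$ is not $(M,\theta)$-thin. Fix the order of the $\alpha_e$, which fixes $\cD$. Use as coordinates the gaps $u_i$ between consecutive values of $\log\alpha_e$. Let $E_i$, $c_i$, $k_i$ be the values of $E_\tau$, $c(\tau)$, $k(\tau)$ in the $i$-th gap, and let $I=\{i:c_i\leq M\}$. A given vertex set occurs for at most $M$ indices in $I$, so $|I|\leq M\theta L$. Condition (3) implies $\sum_{i\in I}u_i\geq\delta L/2$. In these coordinates $\tilde\m_G$ is a constant times $e^{-\sum k_iu_i}F(u)^{-2}$, where
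$$ F(u)=\sum_Te^{-\sum d_i(T)u_i},\qquad d_i(T)={\rm rank}\,E_i-|T\cap E_i|\leq c_i . $$
Here $T$ runs over the spanning trees that span every member of $\cD$.

If $d_i(T)>0$, add an edge of $E_i$ that raises the rank of $T\cap E_i$, and remove the largest edge of the resulting cycle. This lowers $d_i$ and raises no other $d_{i'}$. The new tree still spans each $S\in\cD$, because a cycle whose largest edge is inside $S$ lies in $S$. After at most $M|I|$ exchanges, $d_i=0$ for all $i\in I$. Hence $F$ varies by a factor at most $\sum_{m\leq2M|I|}\binom{2L}{m}=e^{o_\theta(1)L}$ when the $u_i$ with $i\in I$ range over $[0,\infty)$.

Since $k_i\geq1/4$, the region $\sum_Iu_i\geq\delta L/2$ carries at most a fraction $e^{o_\theta(1)L}2^{|I|}e^{-\delta L/16}$ of the integral of $\tilde\m_G$. We take $\theta$ small and apply the first claim.
\endproof

\subsection{Momenta in a primitive graph}

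Let $G_0$ be primitive with $\ell\geq3$ loops. It is simple and has no cut vertex. Call a vertex {\em inner} if it carries no leg. Given $\alpha$, let $p$ be the Gaussian $\R^4$-valued flow on the edges of $G_0$, with density proportional to $\exp(-\sum\alpha_ep_e^2)$. At an inner vertex $v$ there are, up to sign, seven proper partial sums $q$ of the incoming momenta. Set
$$ \Lambda_v=\max_q\ \log^+\frac1{\alpha_vq^2}. $$

\begin{lem}\label{momenta}
There is $\kappa>0$ such that $\int'U_{G_0}^{-2}\;\E_p\exp(\kappa\sum_v\Lambda_v)\leq C^\ell$.
\end{lem}

\proof We have $e^{\kappa\Lambda_v}\leq1+C\sum_q\int_{\alpha_v}^\infty(\sigma/\alpha_v)^\kappa e^{-\sigma q^2}d\sigma/\sigma$. Expand the product over $v$. Each of the at most $8^\ell$ terms is given by a set $W$ of inner vertices and a choice of $q_v$ for $v\in W$. Split each $v\in W$ according to $q_v$, and join its two parts by an edge with parameter $\sigma_v$. If $U'$ is the polynomial of the new graph, then $U_{G_0}^{-2}\,\E_p\prod e^{-\sigma_vq_v^2}=U'^{-2}$. Its largest monomial gives
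$$ U'\geq U_{G_0}^\tr\exp\int_0^\infty r(\tau)\frac{d\tau}\tau . $$
Here $r(\tau)$ is the number of loops that $E_\tau$ loses when the vertices of $W_\tau=\{v\in W:\alpha_v\leq\tau<\sigma_v\}$ are split.

We claim that $r(\tau)\geq|W_\tau|/30-2c(\tau)$. Choose $|W_\tau|/10$ pairwise nonadjacent vertices whose splittings have the same type, $1+3$ or $2+2$. Discard those with a free half-edge, and split the remaining $m\geq|W_\tau|/10-c(\tau)$. The loss of loops is at least $m$ minus the number of resulting components.

A splitting of type $1+3$ amounts to cutting an edge. Every component then has at least four free half-edges, so there are at most $(2m+c(\tau))/4$ components. For type $2+2$, a component that contains a half-vertex contains at least two unsplit vertices, and these form a set with $\partial S\geq6$. So each component has a free half-edge or at least three half-vertices, and there are at most $2m/3+c(\tau)$ components. The claim follows.

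For $\tau\geq1$ we have $c(\tau)=4$. Also $r(\tau)\geq1$ if $W_\tau\neq\emptyset$, since $G_0$ has no cut vertex. Thus $r(\tau)\geq|W_\tau|/270$ in this range. For $\tau<1$ we use the claim together with $2r\geq r/32$. By Lemma \ref{trop}, the integrand in logarithmic coordinates is at most $e^{-\Delta/10}\prod_{v\in W}(\sigma_v/\alpha_v)^{\kappa-1/960}$. Its integral is at most $C^\ell$ for $\kappa=1/2000$.
\endproof

Let $\E_\ell$ denote the mean over $(G_0,\pi,\alpha,p)$, where $(G_0,\pi,\alpha)$ is distributed according to its contribution to $P_\ell$. By \eqref{crude}, Lemmas \ref{trop} and \ref{momenta}, and H\"older's inequality, there is $\kappa>0$ such that
\begin{equation}\label{moments}
\E_\ell\,e^{\kappa\Xi}\leq C^\ell,\qquad \Xi=\ell+\Delta+\sum_v\Lambda_v+\sum_e\alpha_ep_e^2 .
\end{equation}
By Jensen's inequality, $\E_\ell\,e^{M\Xi/\ell}$ stays bounded as $\ell\to\infty$, for every fixed $M$.

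\subsection{Dressings of a primitive graph}

A {\em $j$-dressing} of $G_0$ is a pair $(G,\cF)$ with $\ell+j$ loops and with $G_0$ as a piece. It consists of a {\em block} inserted at each vertex of $G_0$, and an outer block into which the result is inserted. Any of the blocks may be trivial. The dressing is {\em simple} if it consists of one-loop blocks at $j$ distinct inner vertices.

\begin{prop}\label{dress}
There is $\delta_0>0$ with the following property. Let $\delta\leq\delta_0$, let $n$ be large, and let $n/2\leq\ell\leq n$ and $j\leq\delta_0n$. Consider the $j$-dressings of all primitive graphs with $\ell$ loops, on the region where $\cD\subset\cF$ and $\min\alpha_e\geq e^{-\delta n}\max\alpha_e$. Their mass is at most $C(n/6)^jP_\ell$. For fixed $j$, those that are not simple have mass at most $C_j\,\delta\,n^jP_\ell$.
\end{prop}

\proof Fix the scale of $G_0$. In the outer block and in the four blocks at vertices with legs, we bound $U_\cD$ below by the product over the pieces. The logarithmic scale of each piece ranges over an interval of length $2\delta n$. So such a block, with $k$ loops and $s$ pieces, contributes at most
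\begin{equation}\label{block0}
C^k(2\delta n)^s .
\end{equation}
Gaussian integration over the loop momenta writes the remaining factor of $U_\cD^{-2}$ as
$$ U_{G_0}^{-2}\ \E_p\prod_{v\text{ inner}}U_{\gamma_v,\cD}^{-2}\,e^{-Q_v}. $$
Here $\gamma_v$ is the block at $v$. The exponent $Q_v$ is the least value of $\sum\alpha_ek_e^2$ over the flows that carry the four incoming momenta through $\gamma_v$, with the members of $\cD$ contracted.

Fix $p$ and the parameters of $G_0$, and let $\alpha_v$ refer to $G_0$. We claim that the integral over a block $\gamma=\gamma_v$, including its factors $\min(1,d|S|\lambda_S)$, is at most
\begin{equation}\label{block}
C^k\big(\log(j+1)+\Lambda_v/s\big)^s .
\end{equation}
Let $\sigma$ be the least scale at which the four legs of $\gamma$ lie in one cluster of $\gamma$. Put $u=\log(\sigma/\alpha_v)=u_+-u_-$, and let $\Delta_\gamma$ refer to $\gamma$ alone. Note that $d|S|\leq(j+1)^2$. We make three estimates.

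First, a proper divergent cluster of $\gamma$ at scale $\tau$ is also a cluster of $G$, unless it carries a leg of $\gamma$ and $\alpha_v\leq\tau<\sigma$. There are at most four exceptions at each scale. So Lemma \ref{trop} applies to $\gamma$, with the $\lambda_S$ of $G$, at the cost of a factor $e^{u_+}$.

Second, the largest parameter of $\gamma$ is at most $\sigma e^{\Delta_\gamma}$. Hence the factor for $S=\gamma$, taken to be $1$ if $\gamma\notin\cD$, is at most $(j+1)e^{(\Delta_\gamma-u_-)/32}$.

Third, suppose that $u>0$, so that $\gamma\notin\cD$. Delete the edges of $\gamma$ with $\alpha_e\geq\sigma$, and take a component that carries a leg. Its outgoing edges lie in no member of $\cD$ inside $\gamma$, since such a member would carry all four legs. There are at most $2k$ of these edges, and together they carry one of the partial sums $q$. So $Q_v\geq\sigma q^2/2k$, and $e^{-Q_v}\leq8k^2e^{2\Lambda_v-2u}$.

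The integrand in logarithmic coordinates is therefore at most
$$ C^k(j+1)^se^{2\Lambda_v}e^{-(\Delta_\gamma+|u|)/32}. $$
For $M=C(k+\Lambda_v+s\log(j+1))$, the region $\Delta_\gamma+|u|>M$ contributes at most $1$. By \eqref{volume}, the rest contributes at most $C^kM^s/(s-1)!$. This proves \eqref{block}.

By \eqref{count2}, the blocks with $k$ loops and $s$ pieces have total weight at most $C^k(k-s)!$. Give each loop a further weight $8/n$, and sum over $s\leq k\leq j$. If $\delta_0$ is small, \eqref{block0} gives a factor at most $2$ for each of the five special blocks. At an inner vertex, \eqref{block} gives a factor at most
$$ 1+2\sum_{s\geq1}\Big(\frac Cn\Big)^s\Big(\log^s(j+1)+\frac{\Lambda_v^s}{s!}\Big)\leq\exp\frac{C'(\log(j+1)+\Lambda_v)}n . $$
So the mass is at most $C(n/8)^j(j+1)^CP_\ell\,\E_\ell\,e^{C\Xi/n}$. The first assertion follows from \eqref{moments}.

The bound \eqref{block0} also holds at inner vertices. For fixed $j$, a block with $k$ loops at an inner vertex thus contributes at most $C_j(1+\Lambda_v)(\delta n)^{k-1}$. A dressing that is not simple has such a block with $k\geq2$, or a nontrivial special block. In both cases we gain a factor $\delta$.
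\endproof

\subsection{Exponentiation of one-loop insertions}

We now keep track of signs.

\begin{prop}\label{expo}
There are real functions $X,Y$ of $(G_0,\pi,\alpha,p)$, with $|X|+|Y|\leq C\,\Xi$, that have the following property. Fix $j$, $M$ and a small $\delta$. Let $\ell$ be large, $|\ep|,|\omega|\leq M/\ell$ and $|\eta|\leq M/\ell^2$. Then the simple $j$-dressings contribute to the coefficient of $x^{\ell+j}$ in $B_1$, up to a negligible term,
$$ \ell P_\ell\Big(\E_\ell\Big[e^{\ep X/2}\frac{Y^j}{j!}\Big]+O_{j,M}(\delta)\,\ell^j\Big). $$
\end{prop}

\proof Set $X=\log U_{G_0}-\sum_v\log\alpha_v$, with the largest parameter of $G_0$ normalized to $1$. By Proposition \ref{upper} we may restrict the integral for $G$ to $\Delta\leq C_1(\ell+j)$ and $\min\alpha_e\geq e^{-\delta\ell}$. There the factors that involve $\eta$ equal $1+O(1/\ell)$, and $\sum_v\alpha_v^{-\omega/2}=\ell(1+O(\delta))$. Moreover,
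$$ \log U_{G_0}-\sum_{v\in G}\log\alpha_v=X+O(\delta\ell),\qquad \log(U_\cD/U_{G_0})=O(\delta\ell). $$
By Lemma \ref{subtract}, the function $R[U^{-2}(U/U_{G_0})^{\ep/2}]$ is $O(\m_G)$ on the disc $|\ep|\leq1/(\delta\ell)$. For $|\ep|\leq M/\ell$ it therefore equals $R[U^{-2}]+O(\delta)\m_G$. So we may replace the integrand by $\ell\,e^{\ep X/2}R[U^{-2}]$, with an error that is admissible by Proposition \ref{dress}. Since $|X|\leq C_j(\ell+\Delta)$ everywhere, we may then remove the restriction again.

The only proper divergent sets of $G$ are the $j$ blocks. Indeed, completing a divergent set to a union of blocks does not increase $\partial S$, and neither does removing its incomplete blocks. Since $G_0$ is primitive and $\ell$ is large, this leaves no other possibility. Hence $R[U^{-2}]$ is $U_{G_0}^{-2}$ times the mean over $p$ of a product over the blocks. A block at $v$ that carries momentum $q$ integrates to
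$$ \iint\frac{d\alpha\,d\alpha'}{(\alpha+\alpha')^2}\Big(e^{-q^2\alpha\alpha'/(\alpha+\alpha')}-1_{\alpha,\alpha'<\alpha_v}\Big)={\rm const}-\log(\alpha_vq^2). $$
Let $Y_v$ be the sum of these terms over the three channels, with their $O(N)$ weights. These are $(N+4)/6$ for the channel of $\pi$, and $1/3$ for each of the other two. Set $Y=\sum Y_v$, and note that $\sum|Y_v|\leq C\,\Xi$. The sum over the simple dressings is the elementary symmetric function
$$ \sum_{v_1<\cdots<v_j}Y_{v_1}\cdots Y_{v_j}=\frac{Y^j}{j!}+O_j\big(\Xi^{j-1}\max_v|Y_v|\big). $$

It remains to bound the last term. Each $q$ is nonzero on some cycle of $G_0$, so its variance is at least $1/(C\ell)$. Where $\min\alpha_e\geq e^{-\delta\ell}$, the maximum of the $|Y_v|$ is therefore $O(\delta\ell)$ in mean square. The complementary region is negligible. We conclude by \eqref{moments} and the Cauchy--Schwarz inequality.
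\endproof

\section{The Borel singularity}\label{BorelSec}

We now solve \eqref{sys} and prove part (2) of Theorem \ref{main}.

\subsection{Truncated equations}

On the left side of the last equation of \eqref{sys}, substitute for $\omega$ and $\eta$ from the two previous equations, and divide by $x$. This gives
\begin{equation}\label{last}
-r\,\frac{2(B_1-B+rB_2)+\Phi_1A}{x}=\Phi_2\,\frac{A_1+rA_2}{x}.
\end{equation}
At the origin, the linear parts of the four equations determine $\eta$, $x$, $\omega$ and $r$ in succession. So the Jacobian is invertible, and the formal solution without constant term is unique. We mark by $[m]$ the solution obtained by keeping only the graphs with at most $m$ loops. It agrees with the true solution modulo $\ep^m$.

\begin{lem}\label{truncate}
Let $c<e$ and let $m$ be large. The solution $[m]$ is holomorphic for $|\ep|\leq bc/m$. There it satisfies, uniformly in $m$,
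$$ x=-\ep/b+x_2\ep^2+O(\ep^3),\qquad \eta=O(\ep^2),\qquad \omega,r=O(\ep), $$
and the inverse Jacobian differs from its value at the origin by $O(\ep)$.
\end{lem}

\proof Take $c<c'<e$ and $\theta>0$ with $c'e^\theta<e$. By Corollary \ref{major} and Proposition \ref{upper}, the coefficients of $x^L$ in the six series are at most $C_\theta e^{\theta L}(L/e)^L$, for $y$ in a neighborhood of $0$ that depends only on $\theta$. For $|x|\leq c'/m$ and $L\leq m$ we have $e^\theta L|x|/e\leq c'e^{\theta-1}<1$. So the truncated series, and their derivatives of any fixed order, are bounded there independently of $m$. The contraction principle then applies in a ball of radius $O(|\ep|^2)$ around the solution of the linearized equations.
\endproof

Take $m=n+1$ and apply Cauchy's inequality. The coefficients of $\ep^n$ in $\omega$ and $\eta$ are $O((n/bc)^n)$ for every $c<e$. Thus $\cB\omega$ and $\cB\eta$ converge for $|t|<b$.

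\subsection{Absence of cancellation}

Make the change of variable
$$ \ep=\frac{-b\,\zeta}{1-c_1\zeta},\qquad\text{so that}\qquad x=\zeta+c_2\zeta^2+O(\zeta^3),\quad c_2=c_1+b^2x_2 . $$
By \eqref{moments} we can fix a real $c_1$ so large that
\begin{equation}\label{positive}
c_2\ell-bX/2+Y\geq0\quad\text{with probability at least }1-e^{-\ell}.
\end{equation}
Write $\omega=-2\sum_{n\geq1}n\,n!\,f_n\zeta^n$ and $\bar P_\ell=P_\ell/\ell!$. We measure contributions to $f_n$ in this normalization.

\begin{prop}\label{lower}
There is $q<1$ such that
$$ f_n\geq\bar P_n-\frac16\sum_{i<n}2^{-i}\bar P_{n-i}-O(q^n). $$
\end{prop}

\proof Let $\delta_0\leq1/18$ be as in Proposition \ref{dress}, and set $m=\lfloor(1-\delta_0)n\rfloor$. Apply Lemma \ref{truncate} with $c$ close to $e$. It shows that the coefficient of $\zeta^n$ in $\omega^{[m]}$ is negligible.

Since $2m>n$, the graphs with more than $m$ loops act linearly modulo $\zeta^{n+1}$. Mark by $>$ the terms with $m<L\leq n$. The inverse Jacobian gives, modulo $\zeta^{n+1}$,
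\begin{equation}\label{linear}
\omega-\omega^{[m]}=(-2+O(\zeta))B_1^>+O(\zeta)B_2^>+O(1)B^>+O(1)A^>+O(1)A_1^>+O(1)A_2^> .
\end{equation}
The factor $1/x$ in \eqref{last} is compensated here, because $r$ does not occur in the linear parts of the other equations. The arguments and the coefficients on the right can be evaluated on the solution $[n-m+2]$, which is holomorphic for $|\zeta|\leq6/n$. We extract the coefficient of $\zeta^n$ on this circle. There $y=O(1/n)$, $\eta=O(1/n^2)$ and $x^L=O((6/n)^L)$.

Fix $\delta\leq\delta_0$. By Corollary \ref{major} and Proposition \ref{upper}, up to negligible terms only the following four-leg graphs matter, including those that bound the two-leg terms. They are $j$-dressings, with $j\leq\delta_0n$, of a primitive graph with $\ell=n-i$ loops, where $i\leq3\delta_0n$. They have diameter at most $\delta n$, and we may assume $\Delta\leq C_1n$ and $\min\alpha_e\geq e^{-\delta n}$.

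We have $(n/6)^i(n-i)!\leq5^{-i}n!$. By Proposition \ref{dress}, the terms with given $i$ contribute $O((i+1)5^{-i}\bar P_{n-i})$ to $f_n$, with a constant independent of $\delta$. In the two-leg terms the factor ${\rm diam}\,G\leq\delta n$ comes with an additional power of $x$, so these terms are smaller by a factor $\delta$. Choose $J$ so that the total contribution is at most $\frac162^{-i}\bar P_{n-i}$ for all $i>J$.

Now let $i\leq J$. Everything in \eqref{linear}, except for the simple dressings in $-2B_1^>$, contributes $O_J(\delta)\bar P_\ell$ when $n$ is large. On the circle we have $x^{\ell+j}=\zeta^{\ell+j}e^{c_2\ell\zeta}(1+O(1/n))$ and $\ep=-b\zeta+O(1/n^2)$. By Proposition \ref{expo} and \eqref{moments}, the simple dressings contribute
$$ \frac{\bar P_\ell}{n^i}\,[\zeta^i]\ \E_\ell\Big[e^{\zeta(c_2\ell-bX/2)}\sum_{j\leq i}\frac{(\zeta Y)^j}{j!}\Big]=\frac{\bar P_\ell}{i!}\ \E_\ell\Big(\frac{c_2\ell-bX/2+Y}{n}\Big)^i, $$
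up to $O_J(\delta)\bar P_\ell$ and an exponentially small term. For $i=0$ this equals $\bar P_n$. For $i>0$ it is at least $-o(1)\bar P_\ell$, by \eqref{positive} and \eqref{moments}. It remains to take $\delta$ small in terms of $J$.
\endproof

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $f(t)=\sum f_nt^n$. It converges for $|t|<1$, by the upper bound and Lemma \ref{star}. We have $\sum_{i\leq k}2^{-i}(3/4)^{k-i}\leq3\,(3/4)^k$. So Proposition \ref{lower} shows that the coefficient of $t^n$ in $f(t)/(1-3t/4)$ is at least $\frac12\bar P_n-C'q'^n$, for some $C'$ and some $q'<1$. Thus
$$ \frac{f(t)}{1-3t/4}+\frac{C'}{1-q't} $$
has nonnegative coefficients. By Proposition \ref{prim} its radius of convergence is exactly $1$. By Pringsheim's theorem it is singular at $t=1$. The same then holds for $f$, and for $-2tf'(t)$, which is the Borel transform of $\omega$ as a series in $\zeta$.

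The substitution $-\ep/b=\zeta/(1-c_1\zeta)$ is convergent and tangent to the identity. By Lemma \ref{star}, $\cB\omega$ is singular at $t=-b$. This proves part (2), and Corollary \ref{reduce} gives part (1).
\end{proof}

\begin{rem}{\rm
The primitive graphs contribute $2(-1)^{L+1}P_L$ to the coefficient of $g^{L+1}$ in $\beta$. Theorem \ref{main} and Proposition \ref{prim} show that they have the same Borel radius as the full beta function. This is the form, at the exponential level, of the conjecture that primitive graphs dominate in minimal subtraction \cite{MWB}, \cite{KP}. The instanton calculus predicts more precisely that $\beta_k\sim C_N(-1)^kk!\,k^{3+N/2}$. We have not proved the power of $k$ or the constant. We also make no claim about Borel summability, about singularities of $\cB\eta$, or about the exponent $\nu$.}
\end{rem}

\end{document}
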